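\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{On the characters of rational rotation groups and compact simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every extremal character of $\SO_3(\mathbb Q)$ is either finite-dimensional or regular, and the same for the rotation group of any anisotropic ternary quadratic form over a number field. For a compact connected simple Lie group, regarded as an abstract group, every character is shown to be the sum of a continuous positive definite function and one supported on the centre.
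\end{abstract}

\tableofcontents

\section{Introduction}

We study the characters of simple algebraic groups without unipotent elements. A \textbf{character} of an abstract group is a positive definite class function with value $1$ at the identity. The extremal characters correspond to the representations that generate a finite von Neumann factor. A group is \textbf{character rigid} if each of them is finite-dimensional or vanishes outside the centre.

The interest in this property goes back to a conjecture of Connes on lattices in higher rank, see \cite{jones}. Bekka \cite{bekka07} proved it for $\SL_n(\mathbb Z)$, $n\geq 3$, and Peterson and Thom \cite{petersonthom} for $\SL_2$ over infinite fields. Bekka \cite{bekka20} then treated all isotropic simple groups over infinite fields, and non-uniform lattices of higher rank are covered by \cite{dgghl}. These proofs use unipotent elements. A second line of work, by Peterson \cite{peterson}, Boutonnet and Houdayer \cite{bh}, and Bader, Boutonnet, Houdayer and Peterson \cite{bbhp}, uses boundary theory. It shows that the extremal characters of an $S$-arithmetic group of product type are amenable or supported on the centre, and it disposes of the amenable ones when some local factor has property~(T).

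The group $\SO_3(\mathbb Q)$ has no unipotent elements, and none of its non-compact completions has property~(T). To our knowledge it has remained open whether it can generate the hyperfinite II$_1$ factor. We show that it cannot: all anisotropic forms of $\operatorname{PGL}_2$ over number fields are character rigid. We also prove character rigidity for every compact connected simple Lie group, taken without its topology. This extends van der Waerden's continuity theorem \cite{vdw} from matrices to finite factors. The closest earlier result we know is that of Dowerk and Thom \cite{dowerkthom}, which gives continuity for homomorphisms of $\SU(n)$ into Polish SIN groups, and thus for separable factors. As a by-product, Schoenberg's description of positive definite functions on spheres of dimension at least three holds without any regularity assumption.

The plan of the proof comes from the work of Stolz and Thom \cite{stolzthom} on normal subgroups of ultraproducts of compact simple groups. Building on Nikolov and Segal \cite{nikolovsegal}, they compare elements by invariant length functions. In $\SU(2)$ a short element is a product of a bounded number of conjugates of a longer one, and root subgroups carry this to higher rank. We apply this scheme to the length function of a character. It needs two additions. One is an arithmetic form of the statement about $\SU(2)$, which we deduce from a Hasse principle of Colliot-Th\'el\`ene, Coray and Sansuc. The other is Gelfand's trick for a maximal torus. It shows that a character which does not vanish outside the identity has arbitrarily short non-trivial elements.

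\paragraph*{}
Section~\ref{sec:length} collects what we need about length functions and means. Section~\ref{sec:rational} proves bounded generation in quaternion algebras and ends with Theorem~\ref{thm:rational} on rotation groups over number fields. Section~\ref{sec:lie} treats $\SU(2)$, passes to higher rank in Theorem~\ref{thm:lie}, and gives the application to spheres. The results are put together in Main Theorem~\ref{thm:main}.

\paragraph*{}
We take for granted the basic theory of finite von Neumann algebras, of quaternion algebras over number fields and of root systems. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

\section{Length functions and means}\label{sec:length}

\subsection{The length of a character}

A \textbf{pseudo length function} on a group $G$ is a map $\ell\colon G\to[0,\infty[$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\leq\ell(g)+\ell(h)$. It is \textbf{invariant} if it is a class function, and \textbf{discrete} if $\inf_{g\neq1}\ell(g)>0$.

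The GNS construction attaches to a character $\phi$ a von Neumann algebra $\M$ with faithful normal tracial state $\tau$, and a homomorphism $\pi\colon G\to\U(\M)$ whose image generates $\M$, such that $\phi=\tau\circ\pi$. The character is extremal if and only if $\M$ is a factor, and we call it finite-dimensional if $\M$ is. Its \textbf{length} is the invariant pseudo length function
\[\ell(g):=\|\pi(g)-1\|_2.\]

We write $U(g)\xi:=\pi(g)\xi\pi(g)^*$ for the conjugation representation on $L^2(\M)$. In any unitary representation, the projection onto the vectors fixed by a subgroup $T$ is a strong limit of convex combinations of elements of $T$. For $U$ this projection restricts to the conditional expectation $E_T$ of $\M$ onto $\pi(T)'\cap\M$.

The first lemma is the usual greedy averaging argument.

\begin{lemma}\label{lem:average}
Let $\M$ be a factor, $p\in\M$ with $0\leq p\leq1$, and $m\geq1$. There are $x_1,\dots,x_m\in G$ such that
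\[\Big\|\frac1m\sum_{i=1}^mU(x_i)p-\tau(p)\Big\|_2\leq m^{-1/2}.\]
\end{lemma}

\begin{proof}
Put $p_0=p-\tau(p)$, so that $\|p_0\|_2^2\leq\frac14$. Since $E_G=\tau$, the closed convex hull of the orbit of $p_0$ contains $0$. So for any vector $\zeta$ there is $x$ with $\Re\langle U(x)p_0,\zeta\rangle\leq\frac14$. Choosing the $x_i$ one after the other gives $\|\sum_iU(x_i)p_0\|_2^2\leq m$.
\end{proof}

We shall meet elements that are short only on a part of $\M$. For $b\in\M$ put
\[\lambda_b(y):=\|b^*(\pi(y)-1)\|_2,\qquad \delta_b(y):=\|U(y)b-b\|_2 .\]
Then $\delta_b$ is a pseudo length function and $\lambda_b(y^{-1})=\lambda_b(y)$.

\begin{lemma}\label{lem:commutator}
Both $\lambda_b([y,z])$ and $\lambda_b([z,y])$ are at most $2\lambda_b(y)+2\delta_b(z)$.
\end{lemma}

\begin{proof}
Let $u=\pi(y)$ and $v=\pi(z)$. The consecutive terms of
\[b^*uvu^*v^*,\quad b^*vu^*v^*,\quad vb^*u^*v^*,\quad vb^*v^*,\quad b^*\]
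have distances $\lambda_b(y)$, $\delta_b(z)$, $\lambda_b(y)$ and $\delta_b(z)$. Finally $[z,y]=[y,z]^{-1}$.
\end{proof}

\subsection{Means of matrix coefficients}\label{ssec:means}

Let $\Lambda$ be a countable group and $\mu$ the convolution square of a symmetric probability measure with full support. In a unitary representation $V$ the powers of $V(\mu)$ converge strongly to the projection onto the invariant vectors. Hence
\[m_\Lambda(f):=\lim_{n\to\infty}\sum_{h\in\Lambda}\mu^{*n}(h)f(h)\]
exists for every matrix coefficient $f$ and is invariant under translations. By dominated convergence, $m_\Lambda$ commutes with integrals of uniformly bounded families of coefficients. We need two standard facts about $f(h)=\langle V(h)\zeta,\zeta\rangle$.
\begin{itemize}
\item[M1] If $V$ has no non-zero finite-dimensional subrepresentation, then $m_\Lambda(|f|^2)=0$. Indeed, $V\otimes\overline V$ then has no invariant vectors.
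\item[M2] If $\vartheta$ is a finite-dimensional irreducible unitary representation with trace $\chi_\vartheta$, and $P_\vartheta$ is the projection onto the $\vartheta$-isotypic part of $V$, then $m_\Lambda(f\,\overline{\chi_\vartheta})=\|P_\vartheta\zeta\|^2/\dim\vartheta$. This is Schur orthogonality.
\end{itemize}

\section{Rotation groups over number fields}\label{sec:rational}

Throughout this section $k$ is a number field, $D$ is a quaternion division algebra over $k$, and
\[G:=D^\times/k^\times.\]
These groups are exactly the special orthogonal groups of anisotropic ternary forms over $k$. Hamilton's quaternions over $\mathbb Q$ give $\SO_3(\mathbb Q)$. We regard functions on $G$ also as functions on $D^\times$.

For $x\in D$ let $\bar x$ be the conjugate, $N(x)=x\bar x$ the norm, $\Re x=(x+\bar x)/2$, and $\vec x=x-\Re x$ the pure part. Orthogonality refers to the norm form. By the Skolem--Noether theorem, two elements with the same real part and the same norm are conjugate under $D^\times$.

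Let $\Gamma$ be the group of elements of norm $1$, and $S$ the finite non-empty set of places at which $D$ ramifies. The product $\Gamma_S$ of the norm one groups of the completions $D_v$, $v\in S$, is compact. The norm one group is a quadric with a rational point and so has weak approximation. In particular $\Gamma$ is dense in $\Gamma_S$, and we give it the induced topology. The sets
\[\{y\in\Gamma : |N(y-1)|_v<\delta\text{ for all }v\in S\},\qquad\delta>0,\]
form a basis of symmetric neighbourhoods of $1$ that are invariant under conjugation by $D^\times$. We call them \textbf{balls}. Every ball is Zariski dense in the norm one group.

\subsection{Some quaternion algebra}

For a quadratic subfield $K=k(i)$, with $i$ pure, choose $j$ such that $jz=\bar zj$ for all $z\in K$, and put $\beta=j^2\in k^\times$. Every $x\in D$ is uniquely $x_1+x_2j$ with $x_1,x_2\in K$, and
\[N(x)=N(x_1)-\beta N(x_2).\]
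The element $\beta$ is not a norm from $K$. It is a local norm precisely at the places outside $S$.

\begin{lemma}\label{lem:generic}
Let $c\in D\setminus k$, let $W$ be a ball, and let $V_1,\dots,V_m$ be subspaces of $D$, none of which contains all pure quaternions. Then there is $\gamma\in W$ with $\gamma c\gamma^{-1}\notin V_1\cup\dots\cup V_m$.
\end{lemma}

\begin{proof}
The differences of $\Gamma$-conjugates of $c$ span the pure quaternions, because the adjoint representation is irreducible. So each condition $\gamma c\gamma^{-1}\in V_l$ defines a proper closed subset of an irreducible variety in which $W$ is dense.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $x=x_1+x_2j$ with $x_1\neq0$ and put $t=x_1/\bar x_1$. Then $\bar xt$ is conjugate to $x$ under $K^\times$. In particular, with $T=K^\times/k^\times$, we have $h^{-1}\in ThT$ for all $h\in G$.
\end{lemma}

\begin{proof}
For $s=i\bar x_1$ we have $s/\bar s=-\bar t$, and so
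\[sxs^{-1}=x_1-x_2\bar tj=(\bar x_1-x_2j)t=\bar xt.\]
In $G$ the element $\bar x$ is the inverse of $x$. The remaining elements $x_2j$ have order two in $G$.
\end{proof}

For $t\in K\setminus k$ and $m\in D$ define the polynomial
\[P_m(r):=(r-\Re t\,\Re m)^2-N(\vec t\,)N(\vec m).\]

\begin{lemma}\label{lem:traces}
If $r\in k$ and $P_m(r)\in\beta N(K)$, then $t$ has a conjugate $c$ with $\Re(cm)=r$. Moreover there is $r_0\in k$ with $P_t(r_0)\in\beta N(K^\times)$.
\end{lemma}

\begin{proof}
Take $i=\vec t$. For $m'=\Re m+\lambda i+zj$ with $\lambda\in k$ and $z\in K$ we compute
\[\Re(tm')=\Re t\,\Re m-\lambda N(i),\qquad N(\vec m')=\lambda^2N(i)-\beta N(z),\]
and therefore
\begin{equation}\label{eq:trace}
P_{m'}(\Re(tm'))=\beta N(iz).
\end{equation}
If $P_m(r)=\beta N(w)$, let $z=w/i$ and choose $\lambda$ such that $\Re(tm')=r$. Then $P_{m'}(r)=P_m(r)$, so $N(\vec m')=N(\vec m)$. Hence $m'=xmx^{-1}$ for some $x$, and $c=x^{-1}tx$ works. For the last claim apply \eqref{eq:trace} to a conjugate $m'$ of $t$ outside $K$.
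\end{proof}

\subsection{Bounded generation}

The only deep arithmetic result we use is the following one. The case we need also follows from the theory of Ch\^atelet surfaces in \cite{cssd}.

\begin{theorem}[\cite{ccs}, Th\'eor\`eme~A]\label{thm:ccs}
Let $f,f_1,f_2$ be non-degenerate binary quadratic forms over $k$, with $f_1$ or $f_2$ anisotropic. If the variety in $\mathbb P^5$ given by
\[f(U_1,V_1)=f_1(X,Y),\qquad f(U_2,V_2)=f_2(X,Y)\]
has a smooth point over every completion of $k$, then it has a point over $k$.
\end{theorem}

We can now prove the counterpart of the bounded generation lemma for $\SU(2)$ used in \cite{stolzthom}. It is a quantitative form of Margulis' theorem \cite{margulis} on the normal subgroups of $\Gamma$.

\begin{proposition}\label{prop:generation}
For every $t\in D\setminus k$ there is a ball $W$ such that each element of $W$ is a product of eight $D^\times$-conjugates of $t^{\pm1}$.
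\end{proposition}

\begin{proof}
Let $K=k(t)$, write $K_v=K\otimes k_v$, and take $r_0$ from Lemma~\ref{lem:traces}. The sets $\beta N(K_v^\times)$ are open. So there is a ball $W_0$ such that $P_{ty}(r_0)\in\beta N(K_v^\times)$ for all $y\in W_0$ and $v\in S$. Call $y$ \emph{generic} if, for $m=ty$, the number $N(\vec t\,)N(\vec m)$ is not a square in $k$.

Let $y\in W_0$ be generic. Let $f$ be the form $\beta N$ on $K$, and let $f_1$ and $f_2$ be the homogenizations of $P_t$ and $P_{ty}$. These forms are non-degenerate and $f_2$ is anisotropic. We take $(X,Y)=(r_0,1)$ at $v\in S$, and $(X,Y)=(1,0)$ at $v\notin S$. In both cases the values of $f_1$ and $f_2$ lie in $\beta N(K_v^\times)$, which gives a smooth local point. By Theorem~\ref{thm:ccs} there is a point over $k$.

This point has $Y\neq0$. Otherwise $X^2\in\beta N(K)$ would force $X=0$, and then all coordinates would vanish. So $r=X/Y$ satisfies $P_t(r),P_{ty}(r)\in\beta N(K)$. By Lemma~\ref{lem:traces} there are conjugates $c,c'$ of $t$ with
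\[\Re(cty)=r=\Re(c't).\]
Both $cty$ and $c't$ have norm $N(t)^2$, so they are conjugate. Thus $y$ is a product of four conjugates of $t^{\pm1}$.

Now let $W$ be a ball with $W^2\subset W_0$, and let $y\in W$. It suffices to find $y_1\in W$ such that $y_1$ and $y_1^{-1}y$ are generic. Choose a finite place $v\notin S$ at which $K_v$ is a field. Then $D_v=M_2(k_v)$, and $-N(\vec t\,)$ is not a square in $k_v$. The maps
\[y_1\mapsto\Re(ty_1),\qquad y_1\mapsto\Re(t\bar y_1y)\]
are non-zero linear forms on $M_2(k_v)$. The idempotents of rank one span $M_2(k_v)$ and are Zariski dense in an irreducible variety, so there is one, $e$, at which neither form vanishes. Both forms tend to infinity along $\lambda e+\lambda^{-1}(1-e)\in\SL_2(k_v)$ as $\lambda\to\infty$. By weak approximation we may therefore choose $y_1\in W$ with both values as large as we like at $v$. Then for $m=ty_1$ and for $m=ty_1^{-1}y$ the number $-N(\vec m)=(\Re m)^2-N(t)$ is a non-zero square in $k_v$. So $y_1$ and $y_1^{-1}y$ are generic.
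\end{proof}

\begin{corollary}\label{cor:dichotomy}
An invariant pseudo length function on $G$ is discrete, or its restriction to $\Gamma$ is continuous. In particular every finite-dimensional unitary representation of $G$ is continuous on $\Gamma$.
\end{corollary}

\begin{proof}
For each $t\neq1$ in $G$ we have $\ell\leq8\ell(t)$ on some ball. For the second claim use the operator norm: the resulting length function is not discrete, since $G$ is infinite and $\U(n)$ is compact.
\end{proof}

\begin{proposition}\label{prop:finite}
An extremal character of $G$ whose length is not discrete is finite-dimensional.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:dichotomy}, $\pi|\Gamma$ extends to a $\|\cdot\|_2$-continuous homomorphism $\tilde\pi\colon\Gamma_S\to\U(\M)$. By the Peter--Weyl theorem, $\N:=\pi(\Gamma)''$ is a direct sum of matrix algebras. Since $\M$ is a factor, $G$ permutes the summands transitively. They all have the same trace, so $\N$ is finite-dimensional.

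Let $G_0$ consist of those $x\in D^\times$ whose norm is a square in $k_v$ for all $v\in S$. This is a subgroup of finite index. For $x\in G_0$ choose $\tilde x=(x/\sqrt{N(x)})_{v\in S}\in\Gamma_S$. The elements $x$ and $\tilde x$ act in the same way on $\Gamma$, so $w_x:=\tilde\pi(\tilde x)^*\pi(x)$ commutes with $\N$. Since $[x,x']=[\tilde x,\tilde x']$ in $\Gamma_S$, the unitaries $w_x$ also commute with each other. Hence $\M_0:=\pi(G_0)''$ embeds into a matrix algebra over an abelian von Neumann algebra.

The right Hilbert $\M_0$-module $L^2(\M)$ is finitely generated, so $\M$ embeds into a corner of a matrix algebra over $\M_0$. Thus $\M$ satisfies a polynomial identity. Being a factor, it is finite-dimensional.
\end{proof}

\subsection{Spherical functions}

Let $V$ be a unitary representation of $G$ on $H$. We write $H_c$ for the closed span of the finite-dimensional continuous subrepresentations of $V|\Gamma$. It is invariant under $G$. It is also the sum of the isotypic parts for the countably many irreducible continuous representations of $\Gamma_S$.

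Fix a quadratic subfield $K$, let $T=K^\times/k^\times$, and let $P$ be the projection onto the $T$-fixed vectors of $H$.

\begin{lemma}\label{lem:decay}
Let $\eta\perp H_c$ be fixed by $T$, and let $a_1,\dots,a_m\in G$. Then
\[\inf_{h\in G}\ \sum_{l=1}^m\|PV(a_lh)\eta\|^2=0.\]
\end{lemma}

\begin{proof}
We begin with Gelfand's trick. The operator $A_h:=PV(h)P$ on $PH$ depends only on $ThT$, so it is self-adjoint by Lemma~\ref{lem:twist}. A product $A_hA_{h'}$ is a strong limit of convex combinations of operators $A_{hth'}$ with $t\in T$. Thus it is self-adjoint too, and the $A_h$ commute.

Let $\Omega$ be the spectrum of the separable C*-algebra they generate, and $\nu$ the spectral measure of $\eta$ on $\Omega$. For $\omega\in\Omega$ put $\psi_\omega(h)=\omega(A_h)$. This function is real, and it is positive definite because
\[\sum_{a,b}\bar c_ac_bA_{h_a^{-1}h_b}=X^*X\quad\text{for}\quad X=\sum_bc_bV(h_b)P.\]
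We have
\[\langle V(h)\eta,\eta\rangle=\int\psi_\omega(h)\,d\nu(\omega),\qquad F(h):=\|PV(h)\eta\|^2=\int\psi_\omega(h)^2\,d\nu(\omega).\]

Let $\vartheta$ be an irreducible continuous representation of $\Gamma_S$. By M2 the numbers $m_\Gamma(\psi_\omega\overline{\chi_\vartheta})$ are non-negative, and their integral is zero since $\eta\perp H_c$. So for almost all $\omega$ they vanish for all $\vartheta$.

For such $\omega$ consider the GNS representation of $G$ defined by $\psi_\omega$. Its cyclic vector is orthogonal to the $G$-invariant subspace $(H_\omega)_c$, which is therefore zero. By Corollary~\ref{cor:dichotomy} this representation has no non-zero finite-dimensional subrepresentation. Now M1 gives $m_G(\psi_\omega^2)=0$. By translation invariance and integration, the non-negative function $h\mapsto\sum_lF(a_lh)$ has mean zero.
\end{proof}

\subsection{Short elements}

The last step of the next proof uses iterated commutators in the way familiar from the construction of short laws for groups.

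\begin{proposition}\label{prop:short}
Let $\phi$ be an extremal character of $G$. Assume that $\phi(g)\neq0$ for some $g\in D\setminus k$ with $\Re g\neq0$. Then the length of $\phi$ is not discrete.
\end{proposition}

\begin{proof}
Fix an integer $m\geq1$ and $\epsilon>0$. Let $K=k(g)$ and $T=K^\times/k^\times$. We apply the previous subsection to the conjugation representation $U$ on $H=L^2(\M)$, where $P$ extends $E_T$. Write $\pi(g)=\xi+\eta$ with $\xi\in H_c$ and $\eta\perp H_c$. Both vectors are fixed by $T$.

Choose a ball $W$ such that $\|U(\gamma)\xi-\xi\|_2\leq\epsilon$ for all $\gamma\in W$. Since $W$ is invariant under conjugation, the same bound holds for every vector in the closed convex hull of $U(G)\xi$. In particular it holds for all the vectors $PU(h)\xi$.

\emph{Step 1: an element that is short on a part of $\M$.}
By Lemma~\ref{lem:generic} there are $a_1,a_2,a_3$ such that the elements $a_l^{-1}\vec g\,a_l$ span the pure quaternions. By Lemma~\ref{lem:decay} there is $h_0$ with $\|PU(a_lh_0)\eta\|_2\leq\epsilon$ for $l=1,2,3$. The vector $h_0\vec g\,h_0^{-1}$ is not orthogonal to all three $a_l^{-1}\vec g\,a_l$. So for one of the elements $h=a_lh_0$, the conjugate
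\[x=hgh^{-1}=x_1+x_2j\]
has pure part not orthogonal to $\vec g$. This means that $x_1\notin k$. Since also $\Re x_1=\Re g\neq0$, the element $t:=x_1/\bar x_1$ is not in $k$.

Put $b:=E_T(\pi(x))=PU(h)\xi+PU(h)\eta$. Then
\begin{equation}\label{eq:b}
\|b\|\leq1,\qquad\tau(b)=\phi(g),\qquad\delta_b(\gamma)\leq3\epsilon\quad\text{for }\gamma\in W.
\end{equation}
Lemma~\ref{lem:twist} gives the identity on which the proof rests:
\[b^*\pi(t)=E_T(\pi(\bar xt))=E_T(\pi(x))=b.\]
Conjugating it by $\gamma\in W$ and using \eqref{eq:b} twice, we obtain
\[\|b^*\pi(\gamma t\gamma^{-1})-b^*\pi(t)\|_2\leq6\epsilon.\]
By Lemma~\ref{lem:generic} we can choose $\gamma$ with $\gamma t\gamma^{-1}\notin kt$. Then $c:=[\gamma,t]$ satisfies
\[c\in W^2\setminus k,\qquad\lambda_b(c)\leq6\epsilon.\]

\emph{Step 2: an element that is short everywhere.}
Let $p=bb^*$, so that $\tau(p)\geq|\phi(g)|^2$. Take $y_1,\dots,y_m\in D^\times$ as in Lemma~\ref{lem:average} for $p$. For elements $\gamma_l\in W$ still to be chosen, put
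\[z_l=\gamma_ly_l,\quad b_l=U(z_l)b,\quad c_l=z_lcz_l^{-1},\quad d_1=c_1,\quad d_l=[d_{l-1},c_l].\]
If $d_{l-1}\notin k$, the quaternions that commute with $d_{l-1}$ form a subspace of dimension two, and those that anticommute with it form one of dimension at most two. By Lemma~\ref{lem:generic} we can choose $\gamma_l$ such that $c_l$ lies in neither. Then $d_l\neq\pm1$, so $d_l\notin k$. We obtain $d:=d_m\notin k$.

By conjugation invariance of $W$,
\[\lambda_{b_l}(c_l)\leq6\epsilon,\qquad\delta_{b_l}(c_n)\leq6\epsilon\quad\text{for all }l,n.\]
Let $e_n$ be the maximum of the numbers $\delta_{b_l}(d_n)$, $l\leq m$, and $\lambda_{b_l}(d_n)$, $l\leq n$. Then $e_1\leq6\epsilon$, and Lemma~\ref{lem:commutator} gives $e_n\leq2e_{n-1}+12\epsilon$. Hence $\lambda_{b_l}(d)\leq9\cdot2^m\epsilon$ for all $l$.

Put $a=(\pi(d)-1)(\pi(d)-1)^*$. Then $\|a\|\leq4$, $\tau(a)=\ell(d)^2$ and $\tau(b_lb_l^*a)=\lambda_{b_l}(d)^2$. Moreover $\|b_lb_l^*-U(y_l)p\|_2\leq6\epsilon$. So the average of the $b_lb_l^*$ is within $m^{-1/2}+6\epsilon$ of $\tau(p)$, and
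\[|\phi(g)|^2\,\ell(d)^2\leq\tau(p)\tau(a)\leq(9\cdot2^m\epsilon)^2+4m^{-1/2}+24\epsilon.\]
Choosing first $m$ large and then $\epsilon$ small makes $\ell(d)$ arbitrarily small.
\end{proof}

\begin{theorem}\label{thm:rational}
Every extremal character of $G=D^\times/k^\times$ is finite-dimensional or vanishes outside the identity.
\end{theorem}

\begin{proof}
Assume that $\phi$ is not finite-dimensional. By Propositions~\ref{prop:finite} and~\ref{prop:short} it vanishes at all $g\notin k$ with $\Re g\neq0$.

Let $g\neq0$ be pure. By Lemma~\ref{lem:generic} there are conjugates $g_1,g_2,\dots$ of $g$, no two of which are parallel or orthogonal. For $l\neq n$ the element $g_l^{-1}g_n$ is not in $k$ and has non-zero real part. So the $\pi(g_n)$ are orthonormal. They all have inner product $\phi(g)$ with $1$, and Bessel's inequality gives $\phi(g)=0$.
\end{proof}

\section{Compact connected simple Lie groups}\label{sec:lie}

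No continuity or measurability is assumed in this section, and the von Neumann algebras need not be factors or separable. In comparison with Section~\ref{sec:rational}, the advantage is that a torus coset close to the identity meets any given non-central conjugacy class of $\SU(2)$.

\subsection{The group $\SU(2)$}

Let $T\subset\SU(2)$ be the diagonal torus. Let $\pi\colon\SU(2)\to\U(\N)$ be a homomorphism whose image generates the tracial von Neumann algebra $(\N,\tau)$, and put $\Q=\pi(T)'\cap\N$.

\begin{lemma}\label{lem:abelian}
The algebra $\Q$ is abelian.
\end{lemma}

\begin{proof}
The transpose $x^{\mathrm t}$ of any $x\in\SU(2)$ is conjugate to $x$ under $T$. Hence transposition preserves $\tau\circ\pi$ and extends to a trace preserving $*$-anti-automorphism $\sigma$ of $\N$. It fixes $\pi(T)$ pointwise, so it commutes with $E_T$. Therefore
\[\sigma(E_T(\pi(x)))=E_T(\pi(x^{\mathrm t}))=E_T(\pi(x)).\]
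These elements span a dense subspace of $\Q$. So the identity of $\Q$ is an anti-automorphism.
\end{proof}

The next proof is Popa's intertwining argument \cite{popa}.

\begin{lemma}\label{lem:popa}
If $\N$ is of type $\mathrm{II}_1$, then $\inf_{x\in O}\|E_T(\pi(x))\|_2=0$ for every neighbourhood $O$ of $1$ in $\SU(2)$.
\end{lemma}

\begin{proof}
Let $\langle\N,e\rangle$ be the basic construction for $\Q\subset\N$, with its semifinite trace $\Tr$. It is the commutant of an abelian algebra and hence of type I. The projections $e_x=\pi(x)e\pi(x)^*$ satisfy
\[\Tr(e_xe_y)=\|E_T(\pi(x^{-1}y))\|_2^2.\]
Assume that the infimum is $\delta>0$, and cover $\SU(2)$ by $a_1O,\dots,a_mO$. Then $\sum_l\Tr(e_{a_l}e_y)\geq\delta^2$ for all $y$. So the element of least norm in the closed convex hull of the $e_y$ in $L^2(\Tr)$ is non-zero. It is a positive contraction and, being unique, commutes with $\N$. It has a spectral projection $f\neq0$ with $\Tr(f)<\infty$. Now the finite type I algebra $f\langle\N,e\rangle f$ contains the type II$_1$ algebra $\N f$, which is impossible.
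\end{proof}

\begin{proposition}\label{prop:sutwo}
Let $(\M,\tau)$ be a tracial von Neumann algebra and $\pi\colon\SU(2)\to\U(\M)$ a homomorphism. There is a central projection $q$ of $\N:=\pi(\SU(2))''$ such that
\begin{enumerate}
\item $\|(\pi(x)-1)q\|_2\to0$ as $x\to1$,
\item $\tau(\pi(g)(1-q)a)=0$ for all $g\neq\pm1$ and $a\in\N'\cap\M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\N q$ be the type I part of $\N$. It is a product of algebras $C(\Omega_n,M_n(\mathbb C))$. Evaluation at a point of $\Omega_n$ gives a homomorphism $\SU(2)\to\U(n)$, which is continuous by van der Waerden's theorem \cite{vdw}. For each $n$ there are only finitely many of these up to equivalence. So $\pi$ is norm continuous in each factor of the product, and the first claim follows.

For the second claim we may assume that $q\neq1$. The set $O=\{x : 2|x_{11}|>|\operatorname{tr}g|\}$ is a neighbourhood of $1$. For $x\in O$ there is $t\in T$ such that $xt$ has the same trace as $g$, and is therefore conjugate to $g$. The element $(1-q)a$ commutes with $\N$, and $\pi(t)(1-q)a$ commutes with $\pi(T)$. Hence
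\[|\tau(\pi(g)(1-q)a)|=|\tau(E_T(\pi(x))\pi(t)(1-q)a)|\leq\|E_T(\pi(x))(1-q)\|_2\,\|a\|_2.\]
Now apply Lemma~\ref{lem:popa} to $\N(1-q)$.
\end{proof}

\subsection{Higher rank}

Let $G$ be a compact connected Lie group with simple Lie algebra, $T$ a maximal torus, $\Phi$ the root system and $\alpha_1,\dots,\alpha_r$ the simple roots. We use root subgroups as in \cite{nikolovsegal,stolzthom}.

For $\alpha\in\Phi$ there is a homomorphism $\SU(2)\to G$ whose image commutes with $\ker\alpha$. Its restriction to the diagonal is the coroot $\eta_\alpha\colon S^1\to T$, and $\alpha(\eta_\alpha(s))=s^2$. An element of $T$ is central if all roots are trivial on it, and \textbf{regular} if none is.

\begin{lemma}\label{lem:continuous}
Every character $\phi$ of $G$ agrees outside $Z(G)$ with a continuous class function on $G$.
\end{lemma}

\begin{proof}
Let $q_\alpha$ be the projection that Proposition~\ref{prop:sutwo} gives for the root subgroup of $\alpha$. Then
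\[\rho(\epsilon):=\max_{\alpha\in\Phi}\ \sup_{|s-1|\leq\epsilon}\|(\pi(\eta_\alpha(s))-1)q_\alpha\|_2\]
tends to $0$ with $\epsilon$. If $g\in T$ and $\alpha(g)\neq1$, then $g=\eta_\alpha(\mu)g'$ with $\mu\neq\pm1$ and $g'\in\ker\alpha$. Proposition~\ref{prop:sutwo} with $a=\pi(g')$ shows that $\phi(g)=\tau(\pi(g)q_\alpha)$. Consequently
\begin{equation}\label{eq:move}
|\phi(g\eta_\alpha(s))-\phi(g)|\leq\rho(|s-1|)\quad\text{if }\alpha(g)\neq1\text{ and }\alpha(g\eta_\alpha(s))\neq1.
\end{equation}

The map $(s_1,\dots,s_r)\mapsto\prod_l\eta_{\alpha_l}(s_l)$ is a local homeomorphism onto $T$. So \eqref{eq:move} shows that $\phi|T$ is continuous at regular points. Let $g$ and $g'=g\prod_l\eta_{\alpha_l}(s_l)$ be regular, with $|s_l-1|\leq\epsilon$. For $u$ in a dense subset of $T$, all the partial products $gu\prod_{l\leq n}\eta_{\alpha_l}(s_l)$ are regular, and then $|\phi(g'u)-\phi(gu)|\leq r\rho(\epsilon)$. Letting $u\to1$ we see that $\phi$ is uniformly continuous on the regular elements. Its restriction to them extends to a continuous Weyl invariant function $f$ on $T$.

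Now let $g\in T$ be neither central nor regular. Since $\Phi$ is irreducible, there are non-orthogonal roots $\alpha$ and $\alpha'$ with $\alpha(g)\neq1$ and $\alpha'(g)=1$. For $s\neq1$ close to $1$, strictly more roots are non-trivial on $g\eta_\alpha(s)$ than on $g$, and \eqref{eq:move} applies. After at most $|\Phi|$ such steps we reach a regular element. It is arbitrarily close to $g$, and the value of $\phi$ there is arbitrarily close to $\phi(g)$. Thus $\phi(g)=f(g)$. Finally $f$ extends to a continuous class function on $G$.
\end{proof}

It remains to see that positivity survives the separation of the two parts.

\begin{lemma}\label{lem:kernels}
Let a finite group $Z$ act freely by homeomorphisms on a metric space $X$ without isolated points. Let $\kappa$ be a positive semidefinite kernel on $X$ such that $\kappa(zx,z'x)$ does not depend on $x$ for $z,z'\in Z$. Let $f$ be a continuous kernel with $\kappa(x,y)=f(x,y)$ whenever $y\notin Zx$. Then $f$ and $\kappa-f$ are positive semidefinite.
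\end{lemma}

\begin{proof}
Given points $x_1,\dots,x_m$ with coefficients $c_1,\dots,c_m$, replace each $x_a$ by $L$ nearby points with coefficient $c_a/L$, all $mL$ points lying in different orbits. The quadratic forms of $\kappa$ and $f$ on the new points differ only on the diagonal, by $O(1/L)$. Let the points tend to the $x_a$, and then let $L\to\infty$. This proves the claim for $f$.

The kernel $\kappa-f$ vanishes on pairs from different orbits, so we may test it on one orbit $Zx$, with coefficients $c_z$. Take $x'\notin Zx$ and give $zx'$ the coefficient $-c_z$. As $x'\to x$, the form of $\kappa$ on $Zx\cup Zx'$ tends to
\[2\sum_{z,z'}\bar c_zc_{z'}(\kappa-f)(zx,z'x),\]
which is therefore non-negative.
\end{proof}

\begin{theorem}\label{thm:lie}
Let $G$ be a compact connected Lie group with simple Lie algebra. Every character of the abstract group $G$ is the sum of a continuous positive definite class function and a positive definite function supported on $Z(G)$.
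\end{theorem}

\begin{proof}
Apply Lemmas~\ref{lem:continuous} and~\ref{lem:kernels} to $X=G$, $Z=Z(G)$ and $\kappa(x,y)=\phi(x^{-1}y)$.
\end{proof}

\subsection{Positive definite functions on spheres}

A function $f\colon[-1,1]\to\mathbb R$ is \textbf{positive definite on} $S^d$ if the kernel $f(\langle x,y\rangle)$ is positive semidefinite there. Schoenberg \cite{schoenberg} showed that the continuous ones are the convergent non-negative combinations of Gegenbauer polynomials. Christensen and Ressel \cite{christensenressel} removed the continuity assumption for the infinite-dimensional sphere. For radial functions on Euclidean spaces, Crum \cite{crum} weakened it to measurability.

\begin{corollary}\label{cor:spheres}
Let $d\geq3$ and let $f$ be positive definite on $S^d$. Then
\[f=f_0+a\mathbf 1_{\{1\}}+b\mathbf 1_{\{-1\}},\]
where $f_0$ is continuous and positive definite on $S^d$, and $|b|\leq a$.
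\end{corollary}

\begin{proof}
Restrict to a great sphere $S^3=\SU(2)$. The function $x\mapsto f(\frac12\operatorname{tr}x)$ is a non-negative multiple of a character. By Lemma~\ref{lem:continuous}, $f$ agrees on $]-1,1[$ with a continuous function $f_0$ on $[-1,1]$. Now apply Lemma~\ref{lem:kernels} to $X=S^d$ and $Z=\{\pm1\}$.
\end{proof}

\section{Conclusion}

For both classes of groups, a representation in a finite factor is either governed by a compact completion of the group or has the trace of a regular representation, possibly twisted by a central character. Theorem~\ref{thm:rational}, Corollary~\ref{cor:dichotomy} and Theorem~\ref{thm:lie} combine to the following statement.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\phi$ be an extremal character of a group $G$.
\begin{enumerate}
\item Let $G$ be the special orthogonal group of an anisotropic ternary quadratic form over a number field, for example $\SO_3(\mathbb Q)$. Then $\phi$ vanishes outside the identity, or it is the normalized trace of a finite-dimensional irreducible unitary representation. In the second case the representation is continuous on the norm one quaternions, for the topology given by the ramified places.
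\item Let $G$ be a compact connected Lie group with simple Lie algebra, regarded as an abstract group. Then $\phi$ is a one-dimensional character of $Z(G)$ extended by zero, or it is the normalized trace of a continuous irreducible representation.
\end{enumerate}
\end{theorem}

Section~\ref{sec:rational} uses conjugation by all of $D^\times$ and division in $D$. We therefore make no claim about the characters of the norm one group itself, or of its $S$-arithmetic subgroups. Corollary~\ref{cor:spheres} leaves out the sphere $S^2$.

\end{document}
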